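\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\fq{\mathbb{F}_q}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\Tr{{\rm Tr}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Complete caps of optimal order from paraboloids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete cap in a Galois space of dimension $N$ and order $q$ has at least about $\sqrt2\,q^{(N-1)/2}$ points. We prove that this bound gives the correct order of magnitude for every $N\ge 29$. For all $q$ we obtain complete caps of size $O_N(q^{(N-1)/2})$ in $AG(N,q)$, and for all $q>2$ complete caps of size at most $Cq^{(N-1)/2}$ in $PG(N,q)$, with $C$ an absolute constant. The best previous general bound was larger by a factor $\sqrt{\log q}$. For saturating sets we obtain the optimal order in every dimension $N\ge3$.
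\end{abstract}

\section{Introduction}

A set of points of $AG(N,q)$ or $PG(N,q)$ meeting every line at most twice is a {\em cap}. It is {\em complete} when each of the remaining points is {\em covered}, that is, lies on one of its secants. Small complete caps are of interest in Coding Theory. Apart from a few exceptions, a complete $k$-cap in $PG(N,q)$ gives the parity check matrix of a $[k,k-N-1,4]$-code of covering radius $2$, and the covering density grows with $k$.

Counting the points on secants shows that a complete cap has at least about
\begin{equation}\label{trivial}
\sqrt2\,q^{(N-1)/2}
\end{equation}
points. This order is known to be attained for $q$ even and $N$ odd \cite{PS}, in $PG(N,q)$ for $N\equiv1\pmod 4$ \cite{CCMP}, and in $AG(N,3)$ \cite{GV}.

For $q$ odd and $N\equiv0\pmod4$, Giulietti \cite{Giu} obtained complete caps in $AG(N,q)$ by lifting bicovering plane arcs. Anbar, Bartoli, Giulietti and Platoni \cite{ABGP} found such arcs in nodal cubics. For suitable $q$, their caps have size of order $q^{N/2-1/8}$. Probabilistic methods come closer to \eqref{trivial}. A polylogarithmic factor was reached by Kim and Vu \cite{KV} in the plane, and by Bartoli, Marcugini and Pambianco \cite{BMP} in higher dimensions. Recently Schillewaert and Verstra\"ete \cite{SV} found complete caps in $PG(N,q)$ of size
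\begin{equation}\label{SVbound}
(1+o(1))\sqrt{(N+1)\,q^{N-1}\log q},\qquad N \text{ fixed},\ q\to\infty.
\end{equation}

In this paper we remove the logarithm in all but finitely many dimensions.

\begin{theorem}\label{main}
Let $N\ge29$. Then
\begin{itemize}
\item[(i)] for every prime power $q$ there is a complete cap in $AG(N,q)$ of size at most $C_Nq^{(N-1)/2}$, where $C_N$ depends only on $N$;
\item[(ii)] for every prime power $q>2$ there is a complete cap in $PG(N,q)$ of size at most $Cq^{(N-1)/2}$, where $C$ is an absolute constant.
\end{itemize}
\end{theorem}

As far as we know, for even $N$ and large non-square $q$ this order had not been reached even by {\em saturating sets}, whose secants cover the space but which need not be caps; see \cite{DGMP,DMP}. For these, the same idea works in lower dimensions.

\begin{theorem}\label{sat}
For all $N\ge3$ and all $q$, the space $PG(N,q)$ has a saturating set of size at most $Cq^{(N-1)/2}$, where $C$ is an absolute constant.
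\end{theorem}

The logarithm in \eqref{SVbound} is the price of making every point covered by a random-like set. We confine the randomness to four coordinates. A point of $\fq^4$ may then need $\log q$ random trials, but on average it needs a bounded number, which we call its level. We use two blocks of four coordinates. The block with the higher level is carried unchanged by one end of the secant, and tells how many trials are available for the other block. All further coordinates are covered exactly by a triangular system of paraboloids.

Paying for badly covered points in proportion to their density is an idea from the theory of nonlinear covering codes \cite{KSV}. The use of two secants with opposite quadratic characters is due to Giulietti \cite{Giu}, and placing caps over the points of a cap is a standard product method; see \cite{DO,Giu}.

The natural conjecture is that \eqref{trivial} is the right order for all $N\ge2$. We do not prove this: Theorem \ref{main} says nothing about $N\le28$.

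\section{Preliminaries}

We identify $AG(n,q)$ with $\fq^n$. From Section \ref{bases} to the end of Section \ref{pairs}, $q$ is sufficiently large in terms of the dimensions involved, and implied constants depend only on these dimensions.

\subsection{Complete caps from covering pairs}

Let $\cC\subset\fq^j$ be a cap, and let $S_c\subset\fq^f$ be a cap for each $c\in\cC$. Then $\bigcup_c\{c\}\times S_c$ is a cap, since a line either lies over a single point of $\fq^j$ or projects injectively. We call the sets $S_c$ its {\em fibres}.

A pair $(A,B)$ of caps in $\fq^n$ is a {\em covering pair} if
$$
A+tB=\fq^n\qquad\text{for every } t\in\fq^*.
$$
A cap {\em determines} a direction if one of its secants has that direction. The following result is from \cite[Section 3]{CCMP}; the case $r=0$ is trivial.

\begin{proposition}\label{ccmp}
For $q>2$ and $r\ge0$, the space $PG(4r+1,q)$ contains a cap that is the disjoint union of two sets $\cK_1,\cK_2$ of size $(q^{2r+1}-1)/(q-1)$, such that every point off the cap lies on a line meeting both $\cK_1$ and $\cK_2$.
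\end{proposition}

\begin{proposition}\label{lift}
Let $(A,B)$ be a covering pair of complete caps in $\fq^n$.
\begin{itemize}
\item[(i)] The set $(\{0\}\times A)\cup(\{1\}\times B)$ is a complete cap in $AG(n+1,q)$.
\item[(ii)] For $q>2$ and $r\ge0$ there is a complete cap in $PG(4r+1+n,q)$ of size at most $2q^{2r}(|A|+|B|)+q^n$. The term $q^n$ can be omitted if $A$ determines all directions.
\end{itemize}
\end{proposition}
\begin{proof}
(i) A point $(\lambda,P)$ with $\lambda\ne0,1$ is covered because $P\in(1-\lambda)A+\lambda B$. For $\lambda=0,1$ use the completeness of $A$ and $B$.

(ii) Represent the points of $\cK_1\cup\cK_2$ by fixed vectors. Take the points $\langle(c,U)\rangle$ with $c\in\cK_1$, $U\in A$, and $\langle(c,V)\rangle$ with $c\in\cK_2$, $V\in B$. As above, they form a cap. Consider another point $\langle(c,P)\rangle$ with $c\neq0$. If $\langle c\rangle\in\cK_1\cup\cK_2$, it is covered since $A$ and $B$ are complete. Otherwise $c=\lambda c_1+\mu c_2$ with $c_i\in\cK_i$ and $\lambda\mu\ne0$, and it is covered since $P\in\lambda A+\mu B$. There remain fewer than $q^n$ points $\langle(0,P)\rangle$, and such a point is covered if $A$ determines the direction of $P$.
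\end{proof}

\subsection{Conics and paraboloids}\label{bases}

Fix an anisotropic binary quadratic form $\varphi$ over $\fq$ with $\varphi(x,0)=x^2$. It takes every non-zero value $q+1$ times. A {\em parabola} is an affine image in $\fq^2$ of $\{(x,x^2)\}$, and a {\em paraboloid} is an affine image in $\fq^3$ of $\{(x,y,\varphi(x,y))\}$. The graph of any anisotropic binary form is a paraboloid. By an {\em oval} we mean an irreducible conic ($q$ odd) or a hyperoval ($q$ even) in $\fq^2$ with no points at infinity. A {\em base} is a parabola, a paraboloid or an oval.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] Let $\cC\subset\fq^j$ be a base and $a\notin\cC$. Then $\cC$ is a cap, and all but $O(q^{j-2})$ of its points lie on secants through $a$. For an oval this holds also when $a$ is at infinity.
\item[(ii)] A product of paraboloids and at most one parabola is a complete cap.
\end{itemize}
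\end{lemma}
\begin{proof}
(i) A point off an oval lies on at most two tangents. The points of the standard parabola with parameters $x\ne x'$ are collinear with $(a_1,a_2)$ precisely when $(a_1-x)(a_1-x')=a_1^2-a_2$. For a point $(\bar w,\bar z)$ off the parabola, this fails to give a partner for at most three values of $x$. Finally, for $\lambda\ne0,1$ we have $(\bar w,\bar z)=(1-\lambda)(w,\varphi(w))+\lambda(w',\varphi(w'))$ precisely when
$$
\bar w=(1-\lambda)w+\lambda w',\qquad \bar z-\varphi(\bar w)=\lambda(1-\lambda)\varphi(w-w').
$$
So the paraboloid is a cap, and for a point off it each $\lambda$ gives $q+1$ solutions.

(ii) We have just seen that $(1-\lambda)\cC+\lambda\cC=\fq^3$ for a paraboloid $\cC$ and every $\lambda\ne0,1$. Choose a $\lambda$ that works for the parabola, if there is one.
\end{proof}

\subsection{Completing a cap}

For a cap $S$ in an affine space, let $\kappa(S)$ be the smallest size of a complete cap of that space containing $S$. Note that a complete cap $\Phi\subset\fq^f$ satisfies $q|\Phi|^2\ge q^f$.

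\begin{lemma}\label{second}
Let $F,T\subset\fq^f$ be non-empty, and put $\mu=|F||T|/q^f$. For a uniformly random affinity $g$, the set $g(F)$ meets $T$ with probability at least $\mu/(1+\mu)$.
\end{lemma}
\begin{proof}
Let $Z=|g(F)\cap T|$. The affine group is $2$-transitive, so $\mathbb EZ=\mu$ and $\mathbb EZ(Z-1)\le\mu^2$. Now use $\Pr(Z>0)\ge(\mathbb EZ)^2/\mathbb EZ^2$.
\end{proof}

\begin{lemma}\label{random}
Let $F\subset\fq^f$, $f\ge2$, be a complete cap of size at least $q^{\lceil f/2\rceil}$ that determines at least half of the directions. Let $\cC\subset\fq^j$ be a base and $R\subset\cC$. Assume that $|R|\ge|\cC|/3$, or that $\cC$ is an oval, $f$ is odd and $|R|\ge\sqrt q$.

Given complete caps $\Phi_c\subset\fq^f$ for $c\in\cC\setminus R$, there are affine images $\Phi_c$ of $F$, for $c\in R$, such that $\bigcup_{c\in\cC}\{c\}\times\Phi_c$ is a complete cap. If $\cC$ is an oval, this cap can be chosen to determine all directions.
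\end{lemma}
\begin{proof}
Choose the affine images independently at random. Points over $\cC$ are dealt with by their own fibre, so consider $(a,z)$ with $a\notin\cC$. The secants of $\cC$ through $a$ have disjoint pairs of ends. By Lemma \ref{basic}, at least $|R|/3$ of them have an end $c\in R$.

For such a secant write $a=(1-\lambda)c+\lambda c'$. Then $(a,z)$ is covered if $\Phi_c$ meets $T=(z-\lambda\Phi_{c'})/(1-\lambda)$, a set of size at least $q^{(f-1)/2}$. By Lemma \ref{second}, conditionally on $\Phi_{c'}$, this has probability at least $q^{-1/2}/2$ for $f$ even, and at least $1/2$ for $f$ odd. Different secants give independent events. Hence $(a,z)$ is uncovered with probability at most $\exp(-\sqrt q/18)$.

Let $\cC$ be an oval. For a direction $(a,z)$ with $a\neq0$ the same bound holds: use the secants with $c-c'=\lambda a$, and $T=\Phi_{c'}+\lambda z$. A direction $(0,z)$ is determined by each random fibre with probability at least $1/2$. A union bound over the $O(q^{j+f})$ points and directions finishes the proof.
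\end{proof}

Let $F_2$ be an oval and $F_3$ a paraboloid, which determines all directions but one. Obtain $F_{f+2}$ from $F_f$ by Lemma \ref{random}, with $R=\cC$ an oval. Then, for every $f\ge2$, the cap $F_f$ satisfies the hypotheses on $F$ in that lemma and has size $O(q^{\lceil f/2\rceil})$.

\begin{proposition}\label{node}
Let $\cC\subset\fq^j$ be a base and $\cC_0\subset\cC$, with $|\cC_0|\le\frac23|\cC|$. Let $S=\bigcup_{c\in\cC_0}\{c\}\times S_c$, where the $S_c$ are caps in $\fq^f$, $f\ge2$. Put $d=j+f$.
\begin{itemize}
\item[(i)] We have $\kappa(S)\le\sum_c\kappa(S_c)+O(q^{d/2+1})$.
\item[(ii)] Let $\cC$ be an oval. Assume that $f$ is even, or that $\fq^f$ has a complete cap of size $O(q^{f/2})$. Then $S$ lies in a complete cap that determines all directions and has size at most $\sum_c\kappa(S_c)+O(q^{d/2})$.
\end{itemize}
\end{proposition}
\begin{proof}
Complete each $S_c$, and apply Lemma \ref{random} with $F=F_f$ and $R=\cC\setminus\cC_0$. The new fibres have $O(q^{j-1+\lceil f/2\rceil})$ points in all. This gives (i), and also (ii) for $f$ even. For (ii) with $f$ odd, take $R\subset\cC\setminus\cC_0$ of size $\lceil\sqrt q\rceil$, and put the cap of size $O(q^{f/2})$ over the other points of $\cC\setminus\cC_0$.
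\end{proof}

\begin{corollary}\label{flat}
Let $j,f\ge2$ and $d=j+f$. Let $S\subset\fq^j\times\fq^f$ be a union of caps $\{(\gamma,\gamma^2,0,\ldots,0)\}\times S_\gamma$ over at most $q/2$ values of $\gamma$. Then $\kappa(S)\le\sum_\gamma\kappa(S_\gamma)+O(q^{d/2+1})$.
\end{corollary}
\begin{proof}
For $j=2,3$ the points $(\gamma,\gamma^2,0,\ldots)$ lie on a parabola or a paraboloid, and Proposition \ref{node}(i) applies. For $j\ge4$, two of the $j$ coordinates vanish on $S$. Apply Proposition \ref{node}(i) to a parabola in these coordinates, with $\cC_0=\{(0,0)\}$, and use induction on $j$.
\end{proof}

\section{A family of quadratic equations over $\fq$}

We will define a function $\psi:\fq^*\to\fq^*$, and anisotropic binary forms $Q_{\theta,\sigma}$ for $\theta\in\fq^*$, $\sigma\in\fq$. For $\theta,h,e\in\fq^*$ and $r,\tau,\xi,\zeta\in\fq$, consider the equation in $X$
\begin{equation}\label{core}
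Q_{\theta,\,r-he}(X,\tau)+\frac{(\xi-X)^2}{h\,\psi(e)}=\zeta .
\end{equation}
Call two values of $e$ {\em complementary} for $(\theta,h,r)$ if, for every $(\tau,\xi,\zeta)\in\fq^3$, equation \eqref{core} has a solution in $\fq$ for at least one of them.

\begin{lemma}\label{compl}
The function $\psi$ and the forms $Q_{\theta,\sigma}$ can be chosen so that the following holds for all $h\in\fq^*$ and $r\in\fq$. For at least half of the $\theta\in\fq^*$ there are sets $E,E'\subset\fq^*$, each of size at least $q/5$, such that any $e\in E$ and $e'\in E'$ are complementary for $(\theta,h,r)$.
\end{lemma}

The proof depends on the parity of $q$.

\subsection{$q$ odd}
Let $\chi$ be the quadratic character and $\nu$ a non-square. Put $\psi(e)=e$ and
$$
Q_{\theta,\sigma}(X,Y)=\begin{cases}X^2/(\sigma+\theta)-\nu Y^2&\text{if }\chi(\sigma+\theta)=1,\\ X^2-\nu Y^2&\text{otherwise.}\end{cases}
$$
Take any $\theta$ with $D=r+\theta\ne0$. Let $E$ and $E'$ consist of the $e$ with $\chi(D-he)=1$ and with $\chi(e)=1$ and $\chi(e)=-1$, respectively. Since $\sum_e\chi(e(D-he))=-\chi(-h)$, both sets have at least $(q-5)/4$ elements.

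For $e\in E\cup E'$ put $d=D-he$. Then \eqref{core} reads
$$
\frac{D}{dhe}\Big(X-\frac{d\xi}{D}\Big)^2=\zeta+\nu\tau^2-\frac{\xi^2}{D}.
$$
The right-hand side does not depend on $e$. The leading coefficient has character $\chi(Dh)\chi(e)$, which differs on $E$ and $E'$. The claim follows.

\subsection{$q$ even}
Let $\Tr$ be the absolute trace, and fix $\nu_0\ne\nu_1$ of trace $1$. Put $\psi(e)=1$ and
$$
Q_{\theta,\sigma}(X,Y)=(X^2+XY+\nu_{\Tr(\sigma)}Y^2)/\theta .
$$
Let $\rho=1+\theta/h$. We have $\Tr(\rho(\nu_0+\nu_1))=1$ for $q/2$ values $\theta\in\fq^*$. Take one of them, so that $\rho\ne0$. Let $E$ and $E'$ consist of the $e\ne0$ with $\Tr(r-he)=0$ and $\Tr(r-he)=1$, respectively. Both sets have at least $q/2-1$ elements.

Equation \eqref{core} reads
$$
\rho X^2+\tau X+\nu_i\tau^2+L=0,\qquad L=\theta\xi^2/h+\theta\zeta,
$$
with $i=0$ on $E$ and $i=1$ on $E'$. If $\tau=0$ it is solvable. Otherwise it is solvable precisely when $\Tr(\rho\nu_i+\rho L/\tau^2)=0$, which holds for one value of $i$. This completes the proof of Lemma \ref{compl}.

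\subsection{Levels}\label{levels}
Let $I\subset\fq$ with $\sqrt q/2\le|I|\le q/2$, and put
$$
\cB=\{(e,y,\varphi(e,y))\mid e\in\fq^*,\ y\in I\}.
$$
Let $\cA$ be any subset of a paraboloid with $|\cA|=\lceil15q^2/|I|\rceil$; thus $|\cA|=O(q^{3/2})$. Put $M=\lceil20\log q\rceil$.

\begin{proposition}\label{level}
There are $\theta_1,\ldots,\theta_M\in\fq^*$, affine images $\cA_1,\ldots,\cA_M$ of $\cA$, and a function $\ell:\fq\times\fq^3\to\{1,\ldots,M\}$ such that:
\begin{itemize}
\item[(i)] $\sum_{h,s}\ell(h,s)=O(q^4)$, and $\ell(0,s)=M$ for all $s$;
\item[(ii)] if $h\ne0$ and $k=\ell(h,s)$, then there are $\beta,\beta'\in\cB$ such that $s-h\beta$ and $s-h\beta'$ lie in $\cA_k$, and the first coordinates $\beta_1,\beta'_1$ are complementary for $(\theta_k,h,s_1)$.
\end{itemize}
\end{proposition}
\begin{proof}
For $k=1,2,\ldots$ choose $\theta_k$ and $\cA_k$ uniformly and independently. For $h\ne0$, let $\ell(h,s)$ be the first $k$ for which $\beta,\beta'$ as in (ii) exist.

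With probability at least $1/2$, the element $\theta_k$ is as in Lemma \ref{compl} for $r=s_1$. In that case the set $\{s-h\beta\mid\beta\in\cB,\ \beta_1\in E\}$ has at least $q|I|/5$ elements. By Lemma \ref{second}, with $\mu\ge3$, the set $\cA_k$ misses it with probability at most $1/4$. The same holds for $E'$. So each $k$ succeeds with probability at least $1/4$.

It follows that $\mathbb E\,\ell(h,s)\le4$ and $\Pr(\ell(h,s)>M)\le q^{-5}$. With positive probability, all these levels are at most $M$ and their sum is at most $12q^4$. Setting $\ell(0,s)=M$ adds only $Mq^3$.
\end{proof}

\section{Covering pairs from paraboloids}\label{pairs}

Let $n=26$ or $n\ge28$, and put $u=\lfloor(n-6)/2\rfloor$, $v=\lceil(n-6)/2\rceil$. We use the objects of Section \ref{levels}, with $|I|=\lfloor q/2\rfloor$ for $n$ even and $|I|=\lfloor\sqrt q\rfloor$ for $n$ odd. Name the $n$ coordinates of $\fq^n$
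$$
x_0,\ldots,x_u,\qquad y_1,\ldots,y_v,\qquad s=(s_1,s_2,s_3),\qquad z_1,z_2 .
$$
With the convention $x_{u+1}=y_{v+1}=0$, consider the two systems
\begin{align}
y_i&=\varphi(x_{2i-1},x_{2i}),&&1\le i\le\lceil u/2\rceil,\label{sysA}\\
x_{i-1}&=\varphi(y_{2i-1},y_{2i}),&&1\le i\le\lceil v/2\rceil.\label{sysB}
\end{align}
Within each system the equations involve disjoint sets of coordinates. Each equation defines a paraboloid, except that the last one defines a parabola when $u$ (respectively $v$) is odd.

Call a coordinate $x_i$ or $y_i$ {\em spare} if it is not the left-hand side of any of these equations. By the choice of $n$, at least the last six $x_i$ and the last five $y_i$ are spare. With $m=\lfloor u/2\rfloor$, put
$$
\omega=(y_v,s),\qquad \omega'=(x_{2m-3},x_{2m-2},x_{2m-1},x_{2m}).
$$
The coordinates in $\omega'$ are spare. Let $G$ be a pair of spare $x_i$ not in $\omega'$. Let $H$ and $K$ be disjoint pairs of spare $y_i$ other than $y_v$. Let $\pi$ be the linear map that exchanges $\omega$ with $\omega'$ and fixes the other coordinates.

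Finally, fix a partition $\fq=J_0\cup J_1$ with $|J_i|\le(q+1)/2$, distinct elements $\gamma_1,\ldots,\gamma_M\in\fq$, and eight distinct points $o_{\varepsilon,i,i'}$ of an oval, where $\varepsilon\in\{1,2\}$ and $i,i'\in\{0,1\}$.

Let $A_\varepsilon$ be the set of points that satisfy \eqref{sysA} and, for some $k\le\ell(\omega')$, the following conditions:
\begin{itemize}
\item[(A1)] $H=o_{\varepsilon,i,i'}$, where $x_{2m-3}\in J_i$ and $x_{2m-1}\in J_{i'}$; $K=(\gamma_k,\gamma_k^2)$; all other spare $y$-coordinates are zero;
\item[(A2)] $s\in\cA_k$ and $z_2=Q_{\theta_k,s_1}(z_1,x_0)$.
\end{itemize}
Let $B_\varepsilon$ be the set of points that satisfy \eqref{sysB} and the following conditions, where $\eta=y_v$ if $y_v\ne0$, and $\eta=1$ otherwise:
\begin{itemize}
\item[(B1)] $G=o_{\varepsilon,i,0}$, where $y_v\in J_i$; all other spare $x$-coordinates are zero;
\item[(B2)] $s=\eta\beta$ for some $\beta\in\cB$, and $z_2=z_1^2/(\eta\,\psi(\beta_1))$.
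\end{itemize}
Put $A=A_1\cup\pi(A_2)$ and $B=B_1\cup\pi(B_2)$. By Proposition \ref{level}(i),
$$
|A_\varepsilon|=q^{u-2}|\cA|\sum_{\omega'}\ell(\omega')=O(q^{u+4}/|I|),\qquad
|B_\varepsilon|=q^{v+1}|\cB|\le q^{v+2}|I|.
$$
For either parity of $n$ this gives
\begin{equation}\label{size}
|A|,|B|=O(q^{n/2}).
\end{equation}

\begin{proposition}\label{cover}
For every $t\in\fq^*$ we have $A+tB=\fq^n$.
\end{proposition}
\begin{proof}
For each $P\in\fq^n$, either $P$ or $\pi(P)$ satisfies $\ell(\omega)\le\ell(\omega')$. So it suffices to show that a point $P$ with this property can be written as $U+tV$ with $U\in A_\varepsilon$, $V\in B_\varepsilon$, for any given $\varepsilon$.

Conditions (A1) and (B1) require $y_v(U)=0$ and $\omega'(V)=0$. Hence we take $y_v(V)=y_v(P)/t$ and $\omega'(U)=\omega'(P)$. This fixes $\eta$. Put $h=t\eta$ and $k=\ell(h,s(P))$. If $y_v(P)\ne0$ then $h=y_v(P)$, and otherwise $\ell(\omega(P))=M$. In both cases
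$$
k\le\ell(\omega(P))\le\ell(\omega'(U)),
$$
so this $k$ is allowed in the definition of $A_\varepsilon$. Now (A1), (B1) and $P=U+tV$ determine all spare coordinates of both $U$ and $V$.

In the order $x_0,y_1,x_1,y_2,\ldots$, the left-hand side of each equation in \eqref{sysA} and \eqref{sysB} precedes the coordinates on its right. We go through the non-spare coordinates backwards. At $y_i$, equation \eqref{sysA} gives $y_i(U)$, and then $P=U+tV$ gives $y_i(V)$. At $x_i$, equation \eqref{sysB} gives $x_i(V)$, and then $P=U+tV$ gives $x_i(U)$. In particular $\tau=x_0(U)$ is fixed before any choice of $s(U)$ or $s(V)$ is made.

Let $\beta,\beta'$ be given by Proposition \ref{level}(ii) for $(h,s(P))$. After possibly exchanging them, equation \eqref{core} has a solution $X$ for
$$
\theta=\theta_k,\quad r=s_1(P),\quad e=\beta_1,\quad \xi=z_1(P),\quad\zeta=z_2(P).
$$
Put $s(U)=s(P)-h\beta$, $s(V)=\eta\beta$, $z_1(U)=X$ and $z_1(V)=(\xi-X)/t$. Define $z_2(U)$ and $z_2(V)$ by (A2) and (B2). Then $z_2(U)+tz_2(V)$ is the left-hand side of \eqref{core}. Thus $P=U+tV$.
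\end{proof}

The set $A$ lies over eight points of an oval in the plane of the coordinates $H$. Likewise, $B$ lies over four points of an oval in the plane of $G$. We next consider the fibres.

\begin{proposition}\label{fibres}
Each of these fibres is a cap $S\subset\fq^{n-2}$ with $\kappa(S)=O(q^{n/2})$.
\end{proposition}
\begin{proof}
Since $\pi$ fixes $G$ and $H$, we may assume that $S$ is a fibre of $A_\varepsilon$ or of $B_\varepsilon$.

{\bf Case 1:} $S$ is a fibre of $A_\varepsilon$. There are at least three spare $y$-coordinates outside $H$, and on $S$ they take the values $(\gamma_k,\gamma_k^2,0,\ldots,0)$. Let $S_k\subset\fq^d$ be the corresponding fibres, so that $d\le n-5$. On $S_k$, each of the triples
$$
(x_{2m-3},x_{2m-2},y_{m-1}),\qquad(x_{2m-1},x_{2m},y_m),\qquad s
$$
ranges over at most two thirds of a paraboloid. Once all three are fixed, a non-empty fibre is the product of the paraboloid in (A2) and the factors given by the remaining equations \eqref{sysA}. By Lemma \ref{basic}(ii) it is a complete cap.

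Hence $S_k$ and $S$ are caps. Applying Proposition \ref{node}(i) to the three triples in turn, we get
$$
\kappa(S_k)\le|S_k|+O\big(q^{d/2+1}+q^2q^{(d-3)/2+1}+q^4q^{(d-6)/2+1}\big)=|S_k|+O(q^{(n-1)/2}).
$$
By Corollary \ref{flat} and \eqref{size},
$$
\kappa(S)\le|S|+O(Mq^{(n-1)/2})+O(q^{n/2})=O(q^{n/2}).
$$

{\bf Case 2:} $S$ is a fibre of $B_\varepsilon$. At least four spare $x$-coordinates outside $G$ vanish on $S$. Deleting all of them gives a set $S'\subset\fq^d$ with $d\le n-6$. The coordinates in the last equation of \eqref{sysB} include $y_v\in J_i$, so they range over at most two thirds of a parabola or paraboloid. Once they are fixed, $s$ ranges over $\eta\cB$, which is at most half of a paraboloid. Once $s$ is fixed as well, the fibre is a product of paraboloids and the parabola in (B2), hence a complete cap.

So $S$ is a cap, and Proposition \ref{node}(i) gives
$$
\kappa(S')\le|S'|+O\big(q^{d/2+1}+q^2q^{(d-2)/2+1}\big)=O(q^{n/2}).
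$$
Corollary \ref{flat}, with the single value $\gamma=0$, gives $\kappa(S)=O(q^{n/2})$.
\end{proof}

\begin{theorem}\label{pair}
Let $n=26$ or $n\ge28$, and let $q$ be sufficiently large. Then $\fq^n$ contains a covering pair of complete caps of size $O(q^{n/2})$, both of which determine all directions.
\end{theorem}
\begin{proof}
By Propositions \ref{cover} and \ref{fibres}, $(A,B)$ is a covering pair of caps. It remains one when $A$ and $B$ are extended to larger caps. So it suffices to apply Proposition \ref{node}(ii) to $A$ and to $B$, with $f=n-2$.

For $n$ even this can be done at once. For $n$ odd, $n-3$ is even and at least $26$. The even case and Proposition \ref{lift}(i) then give a complete cap of size $O(q^{(n-3)/2})$ in $\fq^{n-2}$, so Proposition \ref{node}(ii) applies again.
\end{proof}

\section{Conclusions}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For large $q$, use Theorem \ref{pair} with $n=N-1$, and Proposition \ref{lift}(i). The finitely many remaining $q$ are absorbed in $C_N$.

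(ii) Write $N=4r+1+n$ with $28\le n\le31$. For $q$ larger than an absolute constant $q_0$, Theorem \ref{pair} and Proposition \ref{lift}(ii) give a complete cap of size $O(q^{2r+n/2})=O(q^{(N-1)/2})$. The constant is absolute because $n$ is bounded.

For $2<q\le q_0$, write instead $N=4r+1+3m$ with $2\le m\le5$. Take an anisotropic binary form $\varphi$ over $\mathbb F_{q^m}$ and $\delta\in\mathbb F_{q^m}\setminus\fq$. The graphs of $\varphi$ and $\delta\varphi$ are caps in $\fq^{3m}$. For $t\in\fq^*$ and any $\bar w$, the map $w\mapsto\varphi(w)+(\delta/t)\varphi(\bar w-w)$ has non-degenerate quadratic part $(1+\delta/t)\varphi$, so it is onto $\mathbb F_{q^m}$. Hence the two graphs form a covering pair. Extend them to complete caps, whose sizes are bounded since $q\le q_0$. Proposition \ref{lift}(ii) gives a complete cap of size $O(q^{2r})$.
\end{proof}

\subsection{Saturating sets}

In this section all implied constants are absolute.

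\begin{lemma}\label{basis}
For every $q$ there is a set $D\subset\fq$ of size $O(\sqrt q)$ such that $D+hD=\fq$ for at least half of the $h\in\fq^*$.
\end{lemma}
\begin{proof}
We may assume that $q\ge4$. Let $p$ be the characteristic.

If $p<128$, let $D$ be an additive subgroup with $2\sqrt q\le|D|<2p\sqrt q$. If $D+hD\ne\fq$, then $h$ is a quotient of two non-zero elements of the trace dual of $D$. There are at most $q/4$ such $h$.

If $p>128$, take an additive subgroup $W$ with $|W|\le\sqrt q/4<p|W|$, and $\xi\notin W$. Put $L=\lfloor\sqrt q/(4|W|)\rfloor$ and $T=W+\{0,\xi,\ldots,(L-1)\xi\}$. Then $|T|\ge\sqrt q/8$ and $|T-T|\le\sqrt q/2$. So, for all but at most $q/4$ values of $h$, we have $(T-T)\cap h(T-T)=\{0\}$, and hence $|T+hT|\ge q/64$.

Let $D$ be the sum of $128$ copies of $T$, so that $|D|\le128|T|=O(\sqrt q)$. By Kneser's theorem, $|D+hD|\ge128|T+hT|-127|\Gamma|$, where $\Gamma$ is the additive stabilizer of $D+hD$. For $h$ as above, $\Gamma\ne\fq$ would give $|\Gamma|\le q/p$ and $|D+hD|>q$. Hence $D+hD=\fq$.
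\end{proof}

\begin{proof}[Proof of Theorem \ref{sat}]
For $N$ odd, take two disjoint subspaces of dimension $(N-1)/2$. So let $N=4+2r$. Choose $c_1,c_2,\ldots\in\fq^*$ independently at random. For $h\ne0$, let $\ell(h)$ be the first $k$ with $c_kD+hD=\fq$. By Lemma \ref{basis}, $\mathbb E\,\ell(h)\le2$, so we can fix a choice with $\sum_h\ell(h)\le2q$.

Use homogeneous coordinates $(x_0,\ldots,x_4,w,w')$, with $w,w'\in\fq^r$. Take all the points
\begin{align*}
&(1,0,x,a,0,w,0),&&x\in\fq^*,\ a\in c_kD\text{ for some }k\le\ell(x),\ w\in\fq^r,\\
&(0,1,0,b,y,0,w'),&&b\in D,\ y\in\fq,\ w'\in\fq^r.
\end{align*}
There are $O(q^{r+3/2})$ of them. A point with $x_0=1$, $x_1x_2\ne0$ and $\ell(x_1)\le\ell(x_2)$ lies on one of their secants, because $x_3=a+x_1b$ for some $a\in c_{\ell(x_1)}D$ and $b\in D$. Now add the images of these points under the exchange of $x_1$ and $x_2$. Only points of the three hyperplanes $x_0x_1x_2=0$ can remain uncovered. These have odd dimension, so $O(q^{N/2-1})$ further points suffice.
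\end{proof}

\subsection{Comparison with previous results}

The caps in \cite[Theorem 1]{ABGP} have size at most
$$
\frac{(m_1+m_2)(q-1)}{m_1m_2}\,q^{(N-2)/2},
$$
where $m_1,m_2$ are coprime divisors of $q-1$ with $(m_1m_2,6)=1$ and $m_1m_2\le\sqrt[4]q/3.5$. This bound is at best of order $q^{N/2-1/8}$. For each fixed $N\equiv0\pmod4$ with $N\ge32$, Theorem \ref{main}(i) improves it by a factor of order at least $q^{3/8}$, with no arithmetic condition on $q$. Our construction does not use bicovering arcs and gives no new bound for them.

For each fixed $N\ge29$, Theorem \ref{main}(ii) improves \eqref{SVbound} by a factor of order $\sqrt{\log q}$. By \eqref{trivial}, only the constant can be improved further. For $q$ large the order $q^{(N-1)/2}$ in $PG(N,q)$ is new when $N$ is even, and when $N\equiv3\pmod4$ and $q$ is odd.

Theorem \ref{sat} shows that the shortest $q$-ary linear code of covering radius $2$ and codimension $r\ge4$ has length $\Theta(q^{(r-2)/2})$ for every $q$. For radius $2$, this settles the problem recalled in \cite{DMP} in all codimensions except $r=3$.

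\end{document}
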